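# On properly embedded translating solitons of the mean curvature flow whose ends have prescribed genus

Claude

*Autonomous unpublished manuscript*

**Abstract:** We join parallel copies of a Scherkenoid by small catenoidal necks. In this way, every open orientable surface with at most two limit ends, other than the once-punctured closed surfaces of positive genus, is properly embedded in $\mathbb R^3$ as a translating soliton of bounded curvature.

**Key Words:** Mean curvature flow, translating soliton, singular perturbation, Scherkenoid, infinite genus, limit end.

**AMS Subject Classification:** 53E10, 53A10

## 1 - Introduction.

**1.1 - Main Result.** A **translator** is a surface in $\mathbb R^3$ which the mean curvature flow carries upwards at unit speed. If $N$ is its unit normal and $HN$ its mean curvature vector, this means that
$$\mathcal M:=H-\langle N,e_z\rangle=0.\tag{1.1}$$
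Equivalently, the surface is minimal for Ilmanen's metric $\bar g:=e^z\delta$.

Smith [18] used Costa-Hoffman-Meeks surfaces to construct complete embedded translators with three ends and arbitrary finite genus. Dávila, del Pino & Nguyen [5] obtained three-ended examples of large genus. Translating annuli are found in [3] and [11], and periodic examples of infinite genus in [10] and [15]. For recent restrictions on translators of finite entropy, see [7] and [16].

We allow any number of ends, and we prescribe separately for each end whether it carries infinite genus. An end of a surface is **planar** if it has a neighbourhood of genus zero, and otherwise has **infinite genus**. A **limit end** is a non-isolated point of the space of ends.

**Theorem A**

*Let $S_0$ be a connected, open, orientable surface with at most two limit ends. If $S_0$ has only one end, suppose that its genus is $0$ or $\infty$. Then there exists a properly embedded translator in $\mathbb R^3$, with bounded second fundamental form, which is diffeomorphic to $S_0$.*

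**Remark:** The topological types of [18] are those with three ends, all planar. Theorem A gives every finite genus with any number $k\geq2$ of ends. For all $1\leq l\leq k$, it gives a translator with $k$ ends of which exactly $l$ have infinite genus. It also gives infinitely many ends, of which finitely or infinitely many may have infinite genus. We know of no earlier embedded translator having several isolated ends of infinite genus.

**Remark:** By Collin, Kusner, Meeks & Rosenberg [4], a properly embedded minimal surface in $\mathbb R^3$ has at most two limit ends. Thus, leaving aside one end with finite positive genus, Theorem A realises by translators every topological type that their theorem permits. The corresponding question for minimal surfaces of infinite genus is the subject of Meeks' Infinite Topology Conjecture (see [14]).

**Remark:** One would like to decide the question for every open orientable surface. We do not do so. Our construction yields neither one end with finite positive genus nor more than two limit ends, and we do not claim that these cases are impossible. Unlike those of [18], our ends are not paraboloidal.

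Theorem A is deduced in Section 6.3 from the following result. Here $\Sigma$ is the simply connected translator of Section 2.1, which has period $2we_x$.

**Theorem B**

*There exist a vector $e$, a point $p_*\in\Sigma$ and $\epsilon_0>0$ with the following property. Let $\epsilon<\epsilon_0$, let $h:=2\epsilon\log(1/\epsilon)$, and let $I\subseteq\mathbb Z$ be an interval. Whenever $i,i+1\in I$, let $\mathcal N_i$ be any subset of $i+2\mathbb Z$. Then there exists a properly embedded translator of bounded curvature which is a small perturbation of the surface obtained from the sheets*
$$\Sigma_i:=\Sigma+ihe,\qquad i\in I,$$
*upon joining $\Sigma_i$ to $\Sigma_{i+1}$ by one catenoidal neck near $p_*+ihe+2nwe_x$ for each $n\in\mathcal N_i$.*

**1.2 - Techniques.** A small neck between two nearby minimal surfaces can be in equilibrium only near a critical point of the distance between them. We therefore look for a translator whose $\bar g$-distance to a nearby translate has infinitely many critical points, all of which survive perturbation. Necks may then be inserted or omitted at each of these points independently.

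Balancing conditions for small necks go back to Traizet [19]. The use of logarithmic singularities, and the reduction to a mismatch of affine functions, follow the linearised doubling method of Kapouleas & McGrath [12]; see also Chu & Stern [2]. The proof is organised as follows.

**A - The Scherkenoid.** Scherkenoids were discovered by Hoffman, Martín & White [10]. In Chapter 2 we construct one directly as a horizontal graph, together with the estimates that we need. We then find a critical point of non-zero index of the distance to a suitable translate.

**B - Green's Operators.** In Chapter 3 we invert the Jacobi operators of the Scherkenoid and of the catenoid.

**C - Surgery.** In Chapter 4 we define the approximate translator. In Chapter 5 we invert its Jacobi operator, modulo six parameters per neck, by passing errors between necks and sheets as in [18]. No estimate depends on the number of necks.

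**D - Existence and Embeddedness.** In Chapter 6 a degree argument determines the parameters, and the maximum principle keeps the sheets apart.

**1.3 - Notation.** We write $a\lesssim b$ when $a\leq Cb$ for a constant $C$ independent of $\epsilon$, of the necks and of their parameters. We write $a\asymp b$ when also $b\lesssim a$.

Our surfaces carry a **scale** $r$, comparable to $1$ away from the necks. For a weight $v>0$, let $\|f\|_{k,v}$ be the supremum of $v^{-1}$ times the $C^{k,1/2}$ norm of $f$ over balls of fixed small radius in the induced metric multiplied by $r^{-2}$. We write $f=O(v)$ when this norm is bounded for the relevant $k$. A second-order operator has **relative size** $\sigma$ if it maps $O(v)$ to $O(\sigma vr^{-2})$.

Let $\chi$ be a cut-off function equal to $1$ over $[0,1]$ and to $0$ over $[2,\infty[$, and set $\chi_a:=\chi(r/a)$. Standard results are collected in Appendix A.

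## 2 - The Scherkenoid.

**2.1 - Construction.** Fix $1<\lambda<\sqrt2$, and denote $s:=\sqrt{\lambda^2-1}$ and $w:=\pi\lambda$. The graph $y=F(x,z)$ is a translator whenever
$$\mathcal QF:=\Delta F-\frac{D^2F(DF,DF)}{1+|DF|^2}+F_z=0.\tag{2.1}$$
Derivatives and differences of solutions satisfy linear elliptic equations with no zeroth-order term.

**Theorem 2.1.1**

*There exists a solution $F:\mathbb R^2\to\mathbb R$ of (2.1) such that*

*(1) $F(-x,z)=-F(x,z)$ and $F(w-x,z)=F(x,z)$;*

*(2) $F>0$ and $0<F_z\leq1/s$ for $0<x<w$; and*

*(3) $F$ and its derivatives decay exponentially as $z\to-\infty$.*

**Proof:** Let $k:=s/\lambda^2$ and, imitating the ancient sine curve of the curve shortening flow, let
$$\Phi:=k^{-1}\operatorname{arcsinh}\big(e^{z/\lambda^2}\sin(x/\lambda)\big).$$
For $0\leq x\leq w$, this function is concave in $x$, and
$$\Phi_z=\frac{\tanh(k\Phi)}s,\qquad(1+|D\Phi|^2)\,\mathcal Q\Phi=\frac{\tanh(k\Phi)}{s\lambda^2\cosh^2(k\Phi)}\geq0.$$

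Consider (2.1) over $(\mathbb R/2w\mathbb Z)\times[-T,0]$, with boundary conditions $F(x,0)=\Phi(x,t)$ and $F_z(x,-T)=0$. A solution is unique, and so has the symmetries (1). For $0\leq x\leq w$, the maximum principle yields
$$\Phi(x,z+t)\leq F(x,z)\leq\Phi(x,t).$$
Hence $0\leq F_z\leq1/s$ along the top edge of this rectangle, and therefore throughout it. Since $F_x$ satisfies a Neumann condition at the bottom, it is bounded by its values at the top. These gradient bounds do not depend on $T$. The continuity method [8], started at $t\ll0$, thus gives a solution for all $t$. Letting $T\to\infty$ gives a solution $F^t$ over $\{z\leq0\}$.

A bounded solution of bounded gradient over $[0,w]\times]-\infty,0]$ which vanishes on the sides decays exponentially. Indeed, (2.1) is then a uniformly elliptic linear equation for $F$, and $e^{\pm\kappa z}(2w^2-x^2)$ are supersolutions of it for small $\kappa$. For large $t$ we may therefore translate $F^t$ vertically so that $\max_xF^t(x,0)=1$. Since $F^t_z\leq1/s$, the domains then exhaust $\mathbb R^2$ as $t\to\infty$, and $|F^t|\leq1+\max(z,0)/s$.

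By Appendix A.2, the graphs subconverge smoothly. The Jacobi field $N_y\geq0$ of the limit cannot vanish, for the limit would then contain a line parallel to the $y$-axis. The limit is thus the graph of an entire solution $F$. The same argument, applied to vertical translates, bounds $DF$ over $\{z\leq0\}$, and (3) follows. The strong maximum principle gives the strict inequalities in (2). $\square$

Let $\Sigma$ be the graph of $F$, oriented so that $N_y>0$. It is real analytic, contains the vertical lines $\{x\in w\mathbb Z,\ y=0\}$, and satisfies
$$|N_z|\leq N_y/s,\qquad yN_z\leq0.\tag{2.2}$$

**2.2 - The Large Scale.** We now describe $\Sigma$ at great heights.

**Lemma 2.2.1**

*Let $(p_n)$ be a sequence in $\Sigma$ with $z(p_n)\to+\infty$. After passing to a subsequence, the component through the origin of the limit of $\Sigma-p_n$ is either*

*(1) the plane $x=0$; or*

*(2) a translate of the grim reaper cylinder $z=G_\lambda(x,\pm y)$ of (A.2), in which case $y(p_n)\to\pm\infty$.*

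**Proof:** Since $F$ is monotone in $z$, the surfaces $\Sigma-te_z$ converge as $t\to+\infty$ to a union of vertical planes. These lie in $\{y\sin(x/\lambda)\geq0\}$, and $y=0$ is not among them, because $F>0$ is increasing for $0<x<w$. They are therefore of the form $x\in w\mathbb Z$. This treats the case where $y(p_n)$ is bounded, and shows that $F(x,z)\to+\infty$ as $z\to+\infty$ for $0<x<w$.

If $y(p_n)\to+\infty$, then the limit lies in a slab of width $w$ and satisfies $0\leq-N_z\leq N_y/s$. By Appendix A.3, it is a vertical plane or a grim reaper cylinder of slope at least $s$. A greater slope would require a width greater than $w$. The case $y(p_n)\to-\infty$ is symmetric. $\square$

Along the curve $x=w/2$ we have $N_x=0$, so that only case (2) occurs there. Define
$$\gamma_0:=e^{z/2}N_y.$$
As a function of $(x,z)$, it is even in $x$ and has period $w$.

**Lemma 2.2.2**

*There exists $\eta>0$ such that $\gamma_0(0,z)\lesssim e^{-\eta z}$ for $z\geq0$.*

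**Proof:** Over $]0,w[\times]0,\infty[$, $\Sigma$ is a graph $z=u(x,y)$, with $u\to-\infty$ as $y\to0$. By Lemma 2.2.1, $u/y\to s$ as $y\to\infty$, locally uniformly in $x$.

Choose $\lambda<\lambda'<\sqrt2$. For small $\delta>0$, consider $u(x,y)-G_{\lambda'}(x-\delta,y)$ over $]\delta,w/2]\times]0,\infty[$. It tends to $-\infty$ as $x\to\delta$, as $y\to0$ and as $y\to\infty$. Along $x=w/2$, it is bounded above independently of $\delta$. Applying the maximum principle and letting $\delta\to0$, we obtain $u\leq G_{\lambda'}+C$ for $x\leq w/2$.

Thus $|x|\lesssim e^{-z/\lambda'^2}$ over the part of $\Sigma$ where $|x|\leq w/2$ and $|y|\leq1$. By (A.1) and interior estimates, $|\nabla x|$ satisfies the same bound along the $z$-axis. Since $N_y\leq|\nabla x|$, the result follows with $\eta=\lambda'^{-2}-1/2$. $\square$

**Lemma 2.2.3**

*There exist arbitrarily large $T$ such that $\gamma_0$ has no critical point at height $T$, and*
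$$\partial_z\gamma_0(0,T)<0<\partial_z\gamma_0(w/2,T).$$

**Proof:** By Lemma 2.2.2, there exist $T_n\to\infty$ with $\partial_z\log\gamma_0(0,T_n)\leq-\eta/2$. By Lemma 2.2.1, $\partial_z\log\gamma_0(w/2,T_n)\to1/2$. Suppose that $p_n$ is a critical point at height $T_n$ for infinitely many $n$. Case (2) of Lemma 2.2.1 is impossible, since along the rulings of the cylinder $N_y$ is a positive constant and $z$ is not constant.

In case (1), Harnack's inequality and (2.2) show that $N_y/N_y(p_n)$ and $N_z/N_y(p_n)$ subconverge to solutions $a$ and $b$ of $\Delta f+f_z=0$ over the $(y,z)$-plane, with $a>0$ and $|b|\leq a/s$. Writing $\Sigma$ locally as a graph over this plane shows that $a_z=b_y$. Apply Appendix A.4 to $a\pm sb$. There exist a measure $\nu$ and a bounded function $\beta$ on the circle such that
$$a=\int E_\omega\,d\nu,\qquad b=\int\beta E_\omega\,d\nu.$$
By uniqueness of the representation, $\omega_z-1=\beta\omega_y$ almost everywhere. In particular, $\nu$ has no atom at $-e_z$. Note also that $E_{e_z}=1$.

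If $y(p_n)\to+\infty$, then $b\leq0$ by (2.2), so that $\beta\leq0$. Thus $\nu$ is carried by $\{\omega_y>0\}\cup\{e_z\}$. Either $a_y>0$ everywhere or $a$ is constant, and in neither case does $e^{z/2}a$ have a critical point. This is absurd, and the case $y(p_n)\to-\infty$ is symmetric.

If $y(p_n)$ is bounded, then by periodicity we may centre the limit at $(0,0,T_n)$ instead. Now $a$ is even in $y$, so that $\nu$ is symmetric. By the choice of $T_n$, the origin is not a critical point of $e^{z/2}a$, and $a$ is not constant. Hence
$$a_y(y,0)=\frac12\int\omega_y\sinh(\omega_yy/2)\,d\nu\neq0\qquad\text{for }y\neq0.$$
There is thus no critical point on the line $z=0$, which is again absurd. $\square$

**2.3 - The Distance Between Translates.** For $|c|<s$, denote
$$\gamma_c:=e^{z/2}\langle N,e_y+ce_z\rangle=\gamma_0(1-cF_z).$$
This is positive by (2.2). To first order in $h$, the $\bar g$-distance from $\Sigma$ to $\Sigma+h(e_y+ce_z)$ is $h\gamma_c$.

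**Theorem 2.3.1**

*There exists $|c|<s$ such that $\gamma_c$ has an isolated critical point at which its gradient has non-zero index.*

**Proof:** Take $T$ large, as in Lemma 2.2.3, and consider the field $D\gamma_0$ over the cylinder $(\mathbb R/2w\mathbb Z)\times[-T,T]$. Along the bottom circle, $\partial_z\gamma_0>0$ by Theorem 2.1.1(3), so that its winding number there is $0$.

Along the top circle, it points vertically downwards at $x=0$ and vertically upwards at $x=w/2$. It thus turns between these points by an odd multiple of $\pi$. By symmetry, it turns by the same amount over each of the other three quarters of the circle. Its degree over the cylinder is therefore non-zero, and the same holds for $D\gamma_c$ for all small $c$.

It remains to show that the critical points of $\gamma_c$ are isolated for all but countably many $c$. They lie in the zero set $Z$ of the analytic function $\det(D\gamma_0,DF_z)$. Along $x=0$ this function is equal to $-\partial_z\gamma_0\cdot F_{xz}$, which does not vanish identically. Thus $Z$ is a countable union of points and analytic arcs.

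If the critical set of $\gamma_c$ is not discrete, then it contains a subarc of $Z$. For distinct values of $c$, the critical sets meet only at critical points of $F_z$. These are isolated, since $F_z$ is a non-constant solution of an elliptic equation in the plane with no zeroth-order term. As $Z$ contains only countably many disjoint arcs, the result follows. $\square$

Fix such a $c$ and such a critical point $p_*$. Denote $e:=e_y+ce_z$, $\gamma:=\gamma_c$ and $\sigma_*:=\gamma(p_*)$, having first translated $\Sigma$ so that $z(p_*)=0$. The surface $\Sigma+te$ is the graph of $F(x,z-ct)+t$. Since $|c|<s$, these surfaces foliate $\mathbb R^3$.

## 3 - Green's Operators.

**3.1 - The Scherkenoid.** Let $J$ be the Jacobi operator of $\Sigma$ (see Appendix A.1), and denote
$$\ell:=z+s^{-1}\sqrt{1+y^2}.$$

**Lemma 3.1.1**

*For all small $\theta>0$, the function $\psi_\theta:=e^{-\theta\ell}(1+2N_y/(s\theta))$ satisfies*
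$$J\psi_\theta\leq-\frac\theta4e^{-\theta\ell}$$
*wherever $z$ is sufficiently large.*

**Proof:** By (A.1), $\mathcal L\ell\geq1$. Since $\nabla\ell$ is bounded, $\mathcal Le^{-\theta\ell}\leq-(\theta/2)e^{-\theta\ell}$ for small $\theta$. Using $JN_y=0$ and $\nabla N_y=-A\nabla y$, we obtain
$$e^{\theta\ell}J\psi_\theta\leq-\frac\theta2+\Big(|A|^2-\frac{N_y}s\Big)+\frac4s|A\nabla\ell|.$$
In case (1) of Lemma 2.2.1, $A\to0$. In case (2), the limit satisfies $|A|^2\leq|A|=|N_z|\leq N_y/s$, and $\nabla\ell$ becomes parallel to its rulings. The result follows. $\square$

Fix a small $\theta$. Let $v_0$ and $v_1$ be smooth, positive, periodic functions over $\Sigma$ such that
$$v_0=v_1=e^{-\theta\ell}\quad\text{for }z\geq1,\qquad v_0=1,\quad v_1=|z|^{-3/2}\quad\text{for }z\leq-1.$$

**Lemma 3.1.2**

*There exists $\psi\asymp v_0$ such that $J\psi\leq-v_1$.*

**Proof:** Let $\psi_1>0$ be periodic, equal to $\psi_\theta$ for $z\gg0$ and to $2-|z|^{-1/2}$ for $z\ll0$. At the bottom, $J$ differs from $\Delta+\partial_z$ by exponentially small terms. Thus, for some $T$ and some $c_1>0$, we have $J\psi_1\leq-c_1v_1$ for $|z|\geq T$.

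Let $\beta\geq0$ be a function of $z$ equal to $1$ for $|z|\leq T$ and to $0$ for $|z|\geq T+1$. Since $N_y$ is a positive Jacobi field, there exists a periodic solution $\phi_n\geq0$ of $J\phi_n=-\beta$ over $\{|z|\leq n\}$ with zero boundary values. Let $m_n$ be its maximum over the band $\{|z|\leq T+1\}$. By the maximum principle, $\phi_n\lesssim m_n\psi_1$, and $\phi_n/N_y$ attains its maximum in this band.

If $m_n\to\infty$, then $\phi_n/m_n$ subconverges to a non-zero Jacobi field $\phi\lesssim\psi_1$ such that $\phi/N_y$ attains its maximum. This quotient is then constant, so that $N_y\lesssim\psi_1$. However, along $x=w/2$, as $z\to+\infty$, $N_y$ has a positive limit whilst $\psi_1\to0$.

Hence a subsequence of $(m_n)$ is bounded, and $\phi_n$ subconverges to a solution $0\leq\phi\lesssim\psi_1$ of $J\phi=-\beta$. For large $C$, a multiple of $\psi_1+C\phi$ is the desired function. $\square$

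In particular, $J$ has a positive minimal Green's function. Let $\mathcal G$ be the corresponding right inverse of $J$. Mark a set of points of $\Sigma\cap\{|z|\leq1\}$ at mutual distances at least $1$. Let $r$ be comparable to the lesser of $1$ and the distance to this set.

**Theorem 3.1.3**

*If $\|E\|_{0,v_1r^{-1/2}}\leq1$, then $f:=\mathcal GE$ satisfies*

*(1) $f=O(v_0)$;*

*(2) near each marked point, $f=\mu+O(r^{4/3})$, where $\mu$ is an affine function of local coordinates and $\|\mu\|\lesssim1$; and*

*(3) for $z\leq-1$, the local $C^{1,1/2}$ norm of $Df$ is $\lesssim|z|^{-1/2}$.*

**Proof:** In the plane, $\Delta r^{3/2}=\frac94r^{-1/2}$. Subtracting from $C\psi$ a multiple of $r^{3/2}$, cut off about each marked point, we thus obtain a barrier, and $|f|\lesssim v_0$. Since $r^{-1/2}\in L^3$, $f$ is locally bounded in $W^{2,3}\subset C^{1,1/3}$. Schauder estimates now yield (1) and (2).

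To prove (3), fix $(x_0,z_0)$ with $z_0\ll0$, let $R:=|z_0|^{1/2}/2$, and consider the rectangle $|x-x_0|\leq R$, $|z-z_0|\leq R^2$. There, $(\Delta+\partial_z)f=O(R^{-3})$. Write $f=f_1+f_2$, where $f_1$ vanishes on the boundary and $(\Delta+\partial_z)f_2=0$. The barrier $R^2-(x-x_0)^2$ gives $|f_1|\lesssim R^{-1}$.

Let $\phi$ be a cut-off function of the rectangle with $|D\phi|^2+|(\Delta+\partial_z)\phi|\lesssim R^{-2}$. For large $K$, the function $\phi^2|Df_2|^2+KR^{-2}f_2^2$ is a subsolution of $\Delta+\partial_z$. Hence $|Df_2|\lesssim R^{-1}$ near the centre. Schauder estimates for $f-f(x_0,z_0)$ complete the proof. $\square$

**Remark:** The gradient bound in (3) is a case of an estimate of Gama, Martín & Møller [6].

**3.2 - The Catenoid.** Give $\mathbb R^3$ coordinates $(\xi,t)\in\mathbb R^2\times\mathbb R$, and let $r:=|\xi|$. Let $C_\tau$ be the catenoid $r=\tau\cosh(t/\tau)$, and let $J_C$ be its Euclidean Jacobi operator.

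**Lemma 3.2.1**

*There exists a right inverse of $J_C$ such that, if $\|E\|_{0,\tau^{1/2}r^{-3/2}}\leq1$, then over the two ends its value $f$ satisfies*
$$f=\mu^\pm(\xi)+O(\tau^{1/2}r^{1/2}),$$
*where $\mu^\pm$ are linear and $\|\mu^\pm\|\lesssim1$.*

**Proof:** By scaling, suppose that $\tau=1$. Then $r^2J_C=\partial_t^2+\partial_\varphi^2+2\operatorname{sech}^2t$, and $r^2E=O(\cosh^{1/2}t)$. Decompose into Fourier modes $e^{in\varphi}$.

For $|n|\geq2$, the operator maps $\cosh^{1/2}t$ to a function no greater than $(5/2-n^2)\cosh^{1/2}t$. There is thus a unique solution of this growth, bounded by $C(n^2-5/2)^{-1}\cosh^{1/2}t$. These bounds are summable.

For $|n|\leq1$, solve with zero Cauchy data at $t=0$. When $n=0$, the homogeneous solutions are $\tanh t$ and $1-t\tanh t$, and variation of constants gives $O(\cosh^{1/2}t)$. When $|n|=1$, they are $\operatorname{sech}t$ and $\sinh t+t\operatorname{sech}t$, and it gives $c_\pm\cosh t+O(\cosh^{1/2}t)$ as $t\to\pm\infty$. The result follows by Schauder estimates. $\square$

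## 4 - Surgery.

**4.1 - The Joined Surface.** Denote
$$L:=\log(1/\epsilon),\qquad h:=2\epsilon L,\qquad\rho:=\epsilon^{1/8}.$$
Choose a small closed disk $U\subset\Sigma$ about $p_*$ containing no other critical point of $\gamma$, and a small $r_0>0$. We require that $2\sigma_*/3<\gamma<3\sigma_*/2$ within distance $4r_0$ of $U$. Each neck is assigned its own parameters
$$(p,\sigma,a)\in\mathcal P:=U\times[\sigma_*/2,2\sigma_*]\times\{a:\mathbb R^2\to\mathbb R\text{ affine},\ \|a\|\leq2\sigma_*\},$$
and we denote $\tau:=\epsilon\sigma$.

We describe the neck indexed by $n\in\mathcal N_i$ after translating by $-ihe-2nwe_x$, so that it joins $\Sigma^-:=\Sigma$ to $\Sigma^+:=\Sigma+he$. Near the neck, normal displacements and mean curvatures are measured in $\bar g$. This multiplies their Euclidean values by the harmless factors $e^{\pm z/2}$. In these units $\mathcal M$ is the $\bar g$-mean curvature, and $J$ is the Laplacian of the induced metric plus a bounded potential.

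Let $(\xi,t)$ be Fermi coordinates for $\bar g$ about $\Sigma^-$. Here $\xi$ are normal coordinates centred at $p$, relative to a fixed frame over $U$, and $t$ increases towards $\Sigma^+$. Then $\Sigma^+$ is the graph of a function
$$\Gamma=h\gamma+O(h^2),\tag{4.1}$$
the error being bounded with all its derivatives. Let $(\xi',t')$ be the corresponding coordinates about $\Sigma^+$, centred at $(0,\Gamma(0))$. The transition map is smooth and within $O(h)$ of the identity. Thus, for $|t|\lesssim h\lesssim|\xi|$,
$$\xi'=\xi+O(h|\xi|),\qquad t'=t-\Gamma(\xi)+O(h^2).\tag{4.2}$$
We write $r$ for $|\xi|$ and, over $\Sigma^+$, for $|\xi'|$. Both are comparable to the distance to the centre.

Let $T$ be the affine map of the coordinates $(\xi,t)$ which sends $0$ to $(0,ha(0))$, and sends the standard basis to the Gram-Schmidt orthonormalisation, with respect to $\bar g$ at that point, of
$$(\partial_1+h(\partial_1a)\partial_t,\ \partial_2+h(\partial_2a)\partial_t,\ \partial_t).$$
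Thus $T=\mathrm{Id}+O(h)$, and $T$ sends $\{t=0\}$ to the graph of $ha$. The **neck** is the part of $T(C_\tau)$ where $r\leq4\rho$.

Over $\Sigma^\pm$, define $\varphi^\pm:=\mp\tau\chi_{r_0}\log(1/r)$. Define the **mismatches** to be the affine functions
$$m^-:=ha-\tau\log(2/\tau),\qquad m^+:=ha+\tau\log(2/\tau)-j^1\Gamma,\tag{4.3}$$
where $j^1\Gamma$ is the first-order Taylor polynomial of $\Gamma$ at $0$. Both are $O(h)$.

**Lemma 4.1.1**

*For $r\geq\epsilon^{3/4}/2$, the two ends of the neck are graphs over $\Sigma^\pm$ of functions which are $O(h)$. For $\rho/2\leq r\leq4\rho$, these functions are equal to $\varphi^\pm+m^\pm+O(h\rho^2)$.*

**Proof:** Over this region, $C_\tau$ has height $O(h)$ and slope $O(\epsilon/r)$. The map $T$ moves its points horizontally by $O(hr)$. The ends of the neck are therefore the graphs of
$$t=ha\pm\tau\operatorname{arccosh}(r/\tau)+O(h^2).$$
Now apply (4.2) to the upper end, and use
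$$\operatorname{arccosh}(r/\tau)=\log(2r/\tau)+O(\tau^2/r^2),\qquad\Gamma=j^1\Gamma+O(hr^2).\quad\square$$

Define the **joined surface** $S$ as follows. For $r\leq\rho$ it is the neck. For $r\geq2\rho$ it consists of the graphs of $\varphi^\pm$. In between, we interpolate by means of $\chi_\rho$. Since $\mathcal N_i$ and $\mathcal N_{i+1}$ have opposite parities, the modifications made on any one sheet have disjoint supports.

**4.2 - The Error.** Extend $r$ to a function over $S$ comparable to $1$ away from the necks. Transfer $v_0$ and $v_1$ to each sheet by translation. Denote
$$\omega:=r^{1/2}+(\epsilon/r)^{1/2},\qquad\|E\|_Y:=\|E\|_{0,v_1\omega/r}.$$
Let $\mu$ be a family of affine functions, one for each end of each neck, and let $\|\mu\|$ be the supremum of their norms. Denote
$$W\mu:=\sum\Delta_0(\chi_\rho\mu^\pm),$$
where $\Delta_0$ is the flat Laplacian in $\xi$ or $\xi'$. Each term is supported in an annulus $\rho\leq r\leq2\rho$.

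**Lemma 4.2.1**

*$\mathcal M(S)=Wm+E_0$, where $\|E_0\|_Y\lesssim\epsilon$.*

**Proof:** For $r\geq\rho$, $S$ is the graph of $G=\varphi^\pm+\chi_\rho(m^\pm+O(h\rho^2))$, which is $O(h)$. Hence $\mathcal M=JG+O(h^2\rho^{-3})$. Since $J-\Delta_0$ has relative size $r^2$, we find that $E_0=O(h)$ for $\rho\leq r\leq2\rho$, and $E_0=O(\epsilon(1+|\log r|))$ for $2\rho\leq r\leq2r_0$. Both bounds are $\lesssim\epsilon r^{-1/2}$. Elsewhere on the sheets, $E_0=0$.

For $r\leq\rho$, consider first $C_\tau$ itself in the Fermi coordinates. Where $r\leq2\tau$, its mean curvature is $O(1)$, by scaling. Elsewhere it consists of the graphs of $G=\pm\tau\operatorname{arccosh}(r/\tau)$. The mean curvature of a graph has the form
$$\alpha^{kl}(\xi,G,DG)G_{kl}+\beta(\xi,G,DG).$$
Since $\bar g=\delta+O(r^2+|t|)$, the coefficients $\alpha^{kl}$ differ from the Euclidean ones by $O(r^2+|G|)$. Since $\Sigma$ is minimal and the coordinates are normal, $\beta=O(|G|+r|DG|+|DG|^2)$. As $C_\tau$ is minimal for $\delta$, its $\bar g$-mean curvature is therefore
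$$O\big((\tau/r)^2\log(2r/\tau)+h\big).\tag{4.4}$$

Next, $T^*\bar g-\bar g$ is $O(h)$ with all its derivatives, and vanishes at $0$. Replacing $C_\tau$ by $T(C_\tau)$ thus changes the mean curvature by $O(hr\cdot\tau/r^2+h)=O(h)$. Finally, for $r\leq\rho$, the bound (4.4) is $\lesssim(\epsilon/r)^{3/2}+\epsilon r^{-1/2}=\epsilon\omega/r$. $\square$

## 5 - Constructing the Green's Operator.

**5.1 - The Approximate Inverse.** We identify functions over $S$ with normal vector fields. Let $S_f$ be the graph of $f$ over $S$. We form it using the geodesics of $\bar g$ near the necks and straight lines far from them. More precisely, over $\Sigma_i$ we use the metric $e^{\zeta(z-ihc)}\delta$, where $\zeta$ is the identity over $[-2,2]$ and is locally constant outside $[-3,3]$. Let $J_S$ be the derivative at $0$ of $f\mapsto\mathcal M(S_f)$.

The coefficients of $J_S$ depend smoothly on the surface and on the metric. On the neck, $T^*\bar g=\delta+O(r)$. Together with Lemma 4.1.1, this yields the following.

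(a) For $r\leq4\rho$, $J_S-J_C$ has relative size $r$.

(b) For $r\geq\epsilon^{3/4}$, $J_S-J$ has relative size $h/r$, and it vanishes away from the disks $r\leq2r_0$.

Let $\|f\|_X$ be the sum of $\|f\|_{2,v_0r}$ and the supremum, over the regions $z\leq-1$ of the translated sheets, of $|z|^{1/2}$ times the local $C^{1,1/2}$ norm of $Df$.

**Theorem 5.1.1**

*There exist linear maps $E\mapsto(f,\mu)$ and $\mathcal R$ such that*
$$J_Sf=E+W\mu+\mathcal RE,$$
*where $\|\mathcal R\|_{Y\to Y}\to0$ uniformly as $\epsilon\to0$. If $\|E\|_Y\leq1$, then $\|\mu\|\lesssim1$ and $\|f\|_X\lesssim\rho^{-1}$. Furthermore, $f=O(v_0)$ everywhere and $f=O(r)$ for $r\leq\rho$.*

**Proof:** Let $\|E\|_Y\leq1$. Write $E=E_1+E_2$, where $E_1:=\chi_{\epsilon^{1/2}}E$ on each neck. Then $E_1=O(\epsilon^{1/2}r^{-3/2})$ and $E_2=O(v_1r^{-1/2})$.

On each neck, solve $J_Cf_1=E_1$ by Lemma 3.2.1, obtaining linear functions $\mu_1^\pm$. On each sheet, let $f_2:=\mathcal GE_2$, with affine parts $\mu_2^\pm$ given by Theorem 3.1.3. Define
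$$f:=\chi_\rho f_1+(1-\chi_{\epsilon^{3/4}})(f_2-\chi_\rho\mu_2),\qquad\mu:=\mu_1-\mu_2.$$
The bounds on $f$ and $\mu$ follow from those two results. It remains to list the terms of $\mathcal RE$ and to divide each by $\omega/r$, which is at least both $r^{-1/2}$ and $\epsilon^{1/2}r^{-3/2}$.

The first summand of $f$ contributes three terms.

- By (a), replacing $J_C$ by $J_S$ produces an error $O(1)$ over $r\leq2\rho$. The quotient is $O(\rho^{1/2})$.
- Cutting off $\mu_1$ produces $W\mu_1$, up to an error $O(1)$ over $\rho\leq r\leq2\rho$. The quotient is $O(\rho^{1/2})$.
- Cutting off $f_1-\mu_1$ produces an error $O(\epsilon^{1/2}\rho^{-3/2})$ over the same annulus. The quotient is $O(\epsilon^{1/2}/\rho)$.

The second summand contributes three more.

- We have $J(\chi_\rho\mu_2)=W\mu_2+O(1)$, the error being supported in $r\leq2\rho$. The quotient is $O(\rho^{1/2})$.
- Cutting off $f_2-\mu_2=O(r^{4/3})$ produces an error $O(r^{-2/3})$ where $r\asymp\epsilon^{3/4}$. The quotient is $O(\epsilon^{1/8})$.
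- By (b), replacing $J$ by $J_S$ produces $O(hr^{-2})$ for $\epsilon^{3/4}\leq r\leq\rho$, and $O(hr^{-3})$ for $\rho\leq r\leq2r_0$. The quotients are $O(L\epsilon^{1/8})$ and $O(h\rho^{-5/2})$.

All of these tend to zero with $\epsilon$. $\square$

## 6 - Existence and Embeddedness.

**6.1 - Existence.** Denote $Q(f):=\mathcal M(S_f)-\mathcal M(S)-J_Sf$.

**Lemma 6.1.1**

*If $\|f\|_X$ and $\|f'\|_X$ are sufficiently small, then*
$$\|Q(f)-Q(f')\|_Y\lesssim\epsilon^{-1/4}(\|f\|_X+\|f'\|_X)\|f-f'\|_X.$$

**Proof:** At scale $r$, the surface $S$ has uniformly bounded geometry, so that $r\mathcal M(S_f)$ is a uniformly smooth function of the scale-invariant $2$-jet of $f/r$. Near the necks, the estimate thus follows from $\omega\gtrsim\epsilon^{1/4}$. At the top of each sheet, it follows from $v_0^2\lesssim v_1$.

At the bottom, the sheet is exponentially close to a vertical plane. For graphs over such a plane, $\mathcal M$ depends only on $(Df,D^2f)$ and is odd in these variables. Thus, up to exponentially small terms, $Q$ is at least cubic in the derivatives of $f$. Each derivative is bounded by a multiple of $|z|^{-1/2}\|f\|_X$, and the cube has the required weight $v_1=|z|^{-3/2}$. $\square$

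**Lemma 6.1.2**

*For small $\epsilon$ and every choice of parameters, there exists $E$ with $\|E\|_Y\lesssim\epsilon$ such that the pair $(f,\mu)$ given by Theorem 5.1.1 satisfies*
$$\mathcal M(S_f)=W(m+\mu).$$
*If there are finitely many necks, then $\mu$ depends continuously on the parameters.*

**Proof:** By Lemma 4.2.1 and Theorem 5.1.1, it suffices to solve
$$E=-E_0-\mathcal RE-Q(f(E)).$$
Over the ball of radius $\epsilon^{9/10}$ in $Y$, the last term has Lipschitz constant $\lesssim\epsilon^{-1/4}\rho^{-2}\epsilon^{9/10}=\epsilon^{2/5}$. The right-hand side is therefore a contraction of this ball, and its fixed point has norm $\lesssim\|E_0\|_Y\lesssim\epsilon$.

Suppose that the parameters converge. The joined surfaces then converge smoothly, and the fixed points subconverge locally uniformly. Both Green's operators of Chapter 3 are continuous under bounded, locally uniform convergence: the first by dominated convergence, and the second mode by mode. By local elliptic estimates, every limit thus solves the limiting equation. By uniqueness it is the fixed point, and continuity follows. $\square$

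**Theorem 6.1.3**

*For small $\epsilon$, there exist parameters and a function $f$ such that $S_f$ is a translator. Furthermore,*
$$\|m\|\lesssim\epsilon,\qquad f=O(\epsilon v_0),\qquad f=O(\epsilon r)\ \text{ for }r\leq\rho.\tag{6.1}$$

**Proof:** Suppose first that there are finitely many necks, say $K$. We must solve $m+\mu=0$. Since $\tau\log(2/\tau)=h\sigma/2+O(\epsilon)$ and $\|\mu\|\lesssim\epsilon$, (4.1) and (4.3) show that, at each neck,
$$\frac{m^-+\mu^-}h=a-\frac\sigma2+O(L^{-1}),$$
$$\frac{(m^++\mu^+)-(m^-+\mu^-)}h=\sigma-\gamma(p)-d\gamma(p)\xi+O(L^{-1}).$$
The errors are uniform in $K$. Consider the map
$$\mathcal P\to\mathbb R^6,\qquad(p,\sigma,a)\mapsto\big(d\gamma(p),\ \sigma-\gamma(p),\ a-\sigma/2\big).$$
Its only zero is the interior point $(p_*,\sigma_*,\sigma_*/2)$. By Theorem 2.3.1, its degree is non-zero, and so too is that of the product of $K$ copies of it.

At every point of $\partial(\mathcal P^K)$, one factor lies in $\partial\mathcal P$. The corresponding component of the product map is then bounded away from zero, independently of $K$. For small $\epsilon$, the errors therefore do not alter the degree, and a solution exists. The bounds (6.1) follow from $m=-\mu$ and Theorem 5.1.1.

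If there are infinitely many necks, exhaust them by finite subsets. By a diagonal argument, the parameters of every neck converge along a subsequence, and the functions $f$ converge locally in $C^2$. The limit is a translator satisfying the same estimates. It is smooth by elliptic regularity. $\square$

**6.2 - Embeddedness.** The bound (6.1) does not by itself separate the sheets, since at great heights they may approach one another faster than $v_0$ decays. There we use the maximum principle.

**Theorem 6.2.1**

*For small $\epsilon$, the translator $S_f$ is properly embedded and has bounded curvature.*

**Proof:** Let $S^i$ be the part of $S_f$ lying over $\Sigma_i$ outside the disks $r<\rho$. It is the graph over this domain of a function $G$ which is small in $C^2$. By Appendix A.2, it is embedded. We claim that it lies strictly between the leaves $\Sigma_i\pm(h/2)e$. Translate so that $i=0$, and write these leaves as the graphs of functions $G^-<0<G^+$ over $\Sigma$.

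Fix a large $T$. Over the disks $\rho\leq r\leq2r_0$, (6.1) yields
$$|G|\leq\tau\log(1/\rho)+C\epsilon\leq h\sigma_*/8+C\epsilon,$$
whereas $|G^\pm|\geq h\sigma_*/3-Ch^2$. Over the rest of $\{z\leq T\}$, we have $|G|\lesssim\epsilon$, whereas $|G^\pm|\gtrsim h$ because $\langle N,e\rangle$ is bounded below there. The claim thus holds for $z\leq T$.

For $z\geq T$, the function $d:=G^+-G$ satisfies a linear equation whose coefficients converge uniformly to those of $J$ as $\epsilon\to0$. By Lemma 3.1.1, for small fixed $\eta>0$ and small $\epsilon$, the function
$$\Psi:=\psi_{\theta/2}\cosh(\eta x)$$
is a strict supersolution of this equation. Since $d\geq-C\epsilon e^{-\theta\ell}$, the quotient $d/\Psi$ has non-negative lower limit at infinity. It is positive along $z=T$ and has no negative interior minimum. Thus $d\geq0$, and $d>0$ by the strong maximum principle. The same argument applies to $G^-$, and the claim follows. In particular, the surfaces $S^i$ are pairwise disjoint.

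Now consider a neck. The catenoid $C_\tau$ has a tubular neighbourhood of radius $\gtrsim\epsilon$, and $f=O(\epsilon\rho)$ for $r\leq\rho$. Where $r\asymp\rho$, its two ends are at distance $\asymp h$ from each other, and $f=O(\epsilon)$. The part of $S_f$ over the neck is therefore embedded, and $S^i$ and $S^{i+1}$ continue it without meeting it again.

By (4.3) and (6.1), for $r\leq\rho$ both $t$ and $\Gamma-t$ are at least $\tau\log(1/\rho)-C\epsilon>0$ on this part of $S_f$. It thus lies strictly between $\Sigma_i$ and $\Sigma_{i+1}$. It consequently misses every other $S^{i'}$ and every neck of a different level. Distinct necks of the same level are far apart. Hence $S_f$ is embedded.

Since the leaves $\Sigma+te$ foliate $\mathbb R^3$, any compact set meets only finitely many of the $S^i$ and finitely many necks. Each of these is closed, and so $S_f$ is proper. Finally, its curvature is $\lesssim1/r\lesssim1/\epsilon$. $\square$

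Theorems 6.1.3 and 6.2.1 prove Theorem B.

**6.3 - Topology.** It remains to choose the necks.

**Proof of Theorem A:** Let $n_i\in\{1,2,\dots,\infty\}$ be the cardinality of $\mathcal N_i$. The translator of Theorem B is connected and orientable, and its genus is $\sum(n_i-1)$. Call a maximal set of consecutive sheets joined by infinitely many necks a **block**, and suppose that every block has one or two sheets.

Each sheet is a plane, and any finite set of necks lies in a compact set. Each block thus determines exactly one isolated end. This end is planar when the block has one sheet, and has infinite genus when it has two. There is one further end for each direction in which $I$ is unbounded. It is the limit of the ends of the blocks in that direction, and it is planar if and only if $n_i=1$ for all $i$ sufficiently far in that direction.

Now let $S_0$ be as in the statement. Its space of ends is compact and metrisable, with at most two non-isolated points. Its isolated ends may therefore be enumerated by an interval of $\mathbb Z$ in such a way that the unbounded directions correspond to the limit ends and converge to them.

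To each isolated planar end assign one sheet. To each isolated end of infinite genus assign two sheets joined by infinitely many necks. Join consecutive blocks by a single neck, with the following two exceptions.

- If a limit end has infinite genus, use two necks between all consecutive blocks sufficiently far in its direction.
- If $S_0$ has finite genus $g>0$, then by hypothesis there are at least two blocks. Use $g+1$ necks between one consecutive pair.

A planar limit end of $S_0$ has only planar ends near it, so that the corresponding end of the translator is planar. If $S_0$ has infinite genus, then it has an end of infinite genus, and so too does the translator. The two surfaces thus have the same genus, and there is a homeomorphism of their spaces of ends which preserves planarity. By Appendix A.5, they are diffeomorphic. $\square$

## A - Standard Results.

**A.1 - Surface Geometry.** Over a translator with shape operator $A$, denote $\mathcal L:=\Delta+\langle\nabla z,\nabla\cdot\rangle$. The linearisation of $\mathcal M$ is the **Jacobi operator** $J:=\mathcal L+|A|^2$, and
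$$\mathcal Lx=\mathcal Ly=0,\qquad\mathcal Lz=1,\qquad JN_x=JN_y=JN_z=0.\tag{A.1}$$

**A.2 - Compactness.** A translator which is a graph over the $(x,z)$-plane, or over a half-plane, is a leaf of a $\bar g$-minimal foliation by its translates in the $y$ direction. It therefore minimises area locally. All translations are homotheties of $\bar g$. Hence, by the regularity theory of area-minimising boundaries, and away from the boundary, such graphs have uniformly bounded curvature with all its derivatives and tubular neighbourhoods of uniform size. Sequences of their translates subconverge smoothly with multiplicity one.

**A.3 - Translating Graphs.** By [9, Theorems 1.1, 2.1 and 2.2], which build on work of Wang and of Spruck & Xiao, a complete connected translator with $N_z\geq0$ is a vertical plane, the bowl soliton, a $\Delta$-wing, or a **grim reaper cylinder**. The bowl and the $\Delta$-wings have a lowest point. Up to translation and rotation about the $z$-axis, a grim reaper cylinder is the graph of
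$$G_\lambda(x,y):=-\lambda^2\log\sin(x/\lambda)+\sqrt{\lambda^2-1}\,y,\qquad0<x<\pi\lambda,\tag{A.2}$$
for some $\lambda\geq1$.

**A.4 - Positive Solutions.** For a unit vector $\omega$ in the $(y,z)$-plane, let
$$E_\omega:=\exp\big(\tfrac12(\omega_yy+(\omega_z-1)z)\big).$$
Every non-negative solution of $\Delta f+f_z=0$ over this plane is equal to $\int E_\omega\,d\nu(\omega)$ for a unique finite non-negative measure $\nu$ on the circle. This is the representation theorem of Caffarelli & Littman [1], applied to $e^{z/2}f$, which solves $\Delta u=u/4$; see also [13].

**A.5 - Classification of Surfaces.** By the theorem of Kerékjártó and Richards [17], two connected open orientable surfaces are homeomorphic, and thus diffeomorphic, if and only if they have the same genus and there is a homeomorphism of their spaces of ends which preserves the set of planar ends.

## B - Bibliography.

[1] Caffarelli L. A., Littman W., Representation formulas for solutions to $\Delta u-u=0$ in $\mathbb R^n$, in *Studies in partial differential equations*, MAA Stud. Math., **23**, (1982), 249–263

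[2] Chu A. C.-P., Stern D., Minimal surface doublings and electrostatics for Schrödinger operators, arXiv:2509.18630

[3] Clutterbuck J., Schnürer O., Schulze F., Stability of translating solutions to mean curvature flow, *Calc. Var. Partial Differential Equations*, **29**, (2007), 281–293

[4] Collin P., Kusner R., Meeks W. H., Rosenberg H., The topology, geometry and conformal structure of properly embedded minimal surfaces, *J. Differential Geom.*, **67**, (2004), 377–393

[5] Dávila J., del Pino M., Nguyen X. H., Finite topology self-translating surfaces for the mean curvature flow in $\mathbb R^3$, *Adv. Math.*, **320**, (2017), 674–729

[6] Gama E. S., Martín F., Møller N. M., Uniqueness of tangent planes and (non-)removable singularities at infinity for collapsed translators, arXiv:2509.11473

[7] Gama E. S., Martín F., Møller N. M., Collapsed translating solitons with planar wings, arXiv:2610.31669

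[8] Gilbarg D., Trudinger N. S., *Elliptic partial differential equations of second order*, Springer-Verlag, Berlin, (2001)

[9] Hoffman D., Ilmanen T., Martín F., White B., Graphical translators for mean curvature flow, *Calc. Var. Partial Differential Equations*, **58**, (2019), arXiv:1805.10860

[10] Hoffman D., Martín F., White B., Scherk-like translators for mean curvature flow, *J. Differential Geom.*, **122**, (2022), 421–465

[11] Hoffman D., Martín F., White B., Translating annuli for mean curvature flow, arXiv:2308.02210

[12] Kapouleas N., McGrath P., Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers, arXiv:2001.04240

[13] Korányi A., A survey of harmonic functions on symmetric spaces, *Proc. Sympos. Pure Math.*, **35**, Part 1, (1979), 323–344

[14] Meeks W. H., Pérez J., The classical theory of minimal surfaces, *Bull. Amer. Math. Soc.*, **48**, (2011), 325–407

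[15] Nguyen X. H., Translating tridents, *Comm. Partial Differential Equations*, **34**, (2009), 257–280

[16] Peng J., Entropy gaps and classification of translating surfaces, arXiv:2612.38718

[17] Richards I., On the classification of noncompact surfaces, *Trans. Amer. Math. Soc.*, **106**, (1963), 259–269

[18] Smith G., On complete embedded translating solitons of the mean curvature flow that are of finite genus, arXiv:1501.04149

[19] Traizet M., An embedded minimal surface with no symmetries, *J. Differential Geom.*, **60**, (2002), 103–153
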